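\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}

\title[Monodromy groups at every prime]{Monodromy groups of polarized automorphic Galois representations at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

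\begin{document}

\begin{abstract}
Let $(\rho_\lambda)_\lambda$ be the compatible system attached to a polarized, regular algebraic, cuspidal automorphic representation of $\GL_n$ over a totally real or imaginary CM field, and let $G_\lambda$ be the Zariski closure of the image of $\rho_\lambda$. If $n$ is divisible by none of $7$, $16$ and $27$, we prove that $G_\lambda^\circ\subset\GL_n$ is the same for all $\lambda$, with no prime excluded. For arbitrary $n$, we prove that every $G_\lambda^\circ$ is a subgroup of maximal rank of one reductive group, and is the whole group exactly when $\rho_\lambda$ is irreducible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main result}

Let $F$ be a totally real or imaginary CM field, and let $\pi$ be a polarizable, regular algebraic, cuspidal automorphic representation of $\GL_n(\bb A_F)$. It gives rise to a compatible system $(\rho_\lambda)_\lambda$ of semisimple representations of $G_F$, and cuspidality is expected to make each $\rho_\lambda$ irreducible. More is expected of the Zariski closure $G_\lambda\subset\GL_n$ of the image. It should be the Galois group of a motive, and so should not depend on $\lambda$ \cite{Ser94,LP92}. This second prediction governs every tensor construction on $\rho_\lambda$, including those with repeated Hodge--Tate weights.

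By theorems of Serre, the component group and the maximal torus of $G_\lambda$ are independent of $\lambda$. The problem is to control the roots. Table \ref{tab} lists the results on irreducibility that are closest to this paper.

\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c}
$n$ & Primes & Reference\\ \hline
all, extremely regular weight & density one & \cite{BLGGT14}\\
all & positive density & \cite{PT15}\\
$\le 6$ & density one & \cite{Xia19}\\
$\le 6$ & all but finitely many & \cite{Hui23}\\
$7\nmid n$, and $4\nmid n$ or $n/4$ prime & density one & \cite{FW25}\\
$4\nmid n$ or $n/4$ prime & density one & \cite{Dai26}
\end{tabular}
\caption{Earlier irreducibility theorems for polarized $\pi$}\label{tab}
\end{table}

For the group itself, see \cite{Hui23} when $n\le6$, and \cite{HL24,TypeA,Spin} for certain groups of type $A$ and certain spin groups. Irreducibility and the maximal torus do not determine the group, as $\mathrm{Sp}_{2r}$ and $\mathrm{SO}_{2r}$ show.

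We strengthen the theorem of Feng and Whitmore \cite{FW25} by determining the identity component $G_\lambda^\circ$, and we do so at every prime. Call a simple factor of a connected reductive group $G\subset\GL_n$ \emph{special} if it is exceptional, or if it has type $D_r$ with $r\ge5$ and its standard representation does not occur in the given $n$-dimensional one.

\begin{theorem}\label{main}
Let $F$ be totally real or imaginary CM, and let $\pi$ be a polarizable, regular algebraic, cuspidal automorphic representation of $\GL_n(\bb A_F)$. There is a split connected reductive group $G\subset\GL_{n,\bb Q}$ such that the following hold for every prime $\ell$ and every $\lambda\mid\ell$.
\begin{enumerate}
\item $G_\lambda^\circ$ is conjugate in $\GL_n(\ol{\bb Q}_\ell)$ to a subgroup $H_\lambda\subset G$ of maximal rank which contains every non-special simple factor of $G$.
\item $H_\lambda=G$ if and only if $\rho_\lambda$ is irreducible.
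\item If $G$ has no special factor, then $H_\lambda=G$. This is always the case when $n$ is divisible by none of $7$, $16$, $27$.
\end{enumerate}
\end{theorem}

Nothing is assumed about $\lambda$. We allow $\ell=2$, ramification of $\pi$ above $\ell$, and trivial residual representation. Let $F^\circ/F$ be the extension cut out by $G_\lambda/G_\lambda^\circ$.

\begin{corollary}
Suppose that $G$ has no special factor. Then every $\rho_\lambda$ is irreducible. Moreover, for every algebraic representation $\xi$ of $\GL_n$, the dimensions and multiplicities of the irreducible constituents of $\xi\circ\rho_\lambda|_{G_{F^\circ}}$ are independent of $\lambda$.
\end{corollary}

In the range of \cite{FW25,Dai26}, part (2) also turns their irreducibility theorems into independence of $G_\lambda^\circ$ on a set of density one, special factors included.

\subsection{Summary of our methods}

We take $G=G^\circ_{\lambda_0}$ for a well-chosen $\lambda_0$. Following \cite{FW25}, we use potential automorphy to attach a compatible system to each simple factor of $G$, and we recombine the factors by a rank argument. The oddness required for this is read off from the vanishing of the adjoint Selmer group at $\lambda_0$ \cite{Tho22}. A second CM field distinguishes symplectic from orthogonal groups. In Section \ref{sec:red} this reduces us to excluding a decomposition $\rho=\bigoplus\rho_i$ into polarized summands at an arbitrary prime $p$.

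We do not try to prove that the $\rho_i$ are potentially automorphic. Instead we deform $\pi$ in a Taylor--Wiles family over a power series ring $B$, and reach a contradiction whether or not the generic member is irreducible.

If it is reducible, the family is stable under twisting one summand by anticyclotomic characters. A Koszul complex lets us follow such a twist from the trivial character to one of order $p$. The result is automorphic, which is incompatible with cuspidality.

If it is irreducible, its exterior square occurs in the cohomology of unitary Shimura varieties of signature $(n-2,2)$. Poincar\'e duality and complex conjugation then show that the family is a polarized representation over $B$ itself. The quadratic relations of the deformation ring force every such representation to be reducible.

Patching with ultrafilters at a point of characteristic zero is due to Pan \cite{Pan22} and Newton--Thorne \cite{NT23}, and was carried out for complexes in \cite{AHTW26}. The propagation of automorphy along a component of a pseudodeformation space, without residual hypotheses, appears in \cite{Pan22,Tho26}. Our use of Frobenius elements at inert primes follows an idea of Xia \cite{Xia19}.

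\subsection{Limitations}

We expect $H_\lambda=G$ for all $n$ and all $\lambda$, and we do not prove this. A proper subgroup of a special factor can produce summands which are not polarized, and our method does not treat these (Example \ref{ex}). We also do not compare the conjugacy classes of Frobenius elements inside $G$.

\subsection{Notation}

We index compatible systems by embeddings $\lambda:\ol{\bb Q}\to\ol{\bb Q}_\ell$. They are semisimple, and weakly compatible in the sense of \cite[\S5.1]{BLGGT14}. For a representation $\rho$ we write $G_\rho$ for the Zariski closure of its image, and $\mf g_\rho$ for the Lie algebra of $G_\rho^{\circ,\mathrm{der}}$. The image of $G_\rho$ in $\PGL_n$ is the \emph{projective monodromy group}. We call $\rho$ \emph{strongly irreducible} if $G_\rho^\circ$ acts irreducibly. The cyclotomic character is $\epsilon$, and $F^+$ is the maximal totally real subfield of $F$.

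\section{Representation-theoretic preliminaries}

\subsection{Compatible systems}

\begin{theorem}[{Serre, Hui; \cite[Theorem 2.4, Remark 2.5]{Hui23}}]\label{serre}
In a compatible system, the field cut out by $G_\lambda/G_\lambda^\circ$ is independent of $\lambda$. So is the conjugacy class of the chain $T_\lambda\cap G_\lambda^{\circ,\mathrm{der}}\subset T_\lambda\subset\GL_n$, where $T_\lambda$ is a maximal torus of $G_\lambda$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.17]{Lar95}}]\label{larsen}
Consider a compatible system with coefficients in $\bb Q$ and connected monodromy groups $\mathbf G_\ell$ over $\bb Q_\ell$. For $\ell$ in a set of density one, the Galois image in $\mathbf G_\ell^{\mathrm{ad}}(\bb Q_\ell)$ contains the image of a hyperspecial subgroup of the simply connected cover of $\mathbf G_\ell^{\mathrm{ad}}$.
\end{theorem}

\begin{lemma}\label{multfree}
Let $\rho$ be irreducible of dimension $n$, with distinct Hodge--Tate weights. A special factor of $G_\rho^\circ$ has type $G_2$, $E_6$, $E_7$ or $D_r$. Its non-trivial irreducible constituents in $\rho$ have dimension $7$, $27$, $56$, or are half-spin representations, respectively. Their dimension divides $n$.
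\end{lemma}

\begin{proof}
By Clifford theory the constituents of $\rho$ under $G_\rho^\circ$ have a common dimension, which divides $n$. Each is a tensor product of representations of the simple factors. The Hodge--Tate cocharacters factor through $G^\circ_\rho$, so these representations have one-dimensional weight spaces. Apply the classification of such representations \cite[\S2.6]{FW25}.
\end{proof}

\subsection{Polarized representations}

Let $F$ be imaginary CM. A pair $(\rho,\mu)$, with $\mu$ a character of $G_{F^+}$, is \emph{polarized and totally odd} if for each complex conjugation $c$ we have $\mu(c)=-1$ and, in a suitable basis,
\begin{equation}\label{pol}
\rho(c\gamma c)=\mu(\gamma)\,{}^t\rho(\gamma)^{-1}\qquad(\gamma\in G_F).
\end{equation}
We let $G_{F^+}$ act on $\ad\rho=\mf{gl}_n$, with $c$ acting by $X\mapsto-{}^tX$. This action respects the Lie bracket. It is the tensor induction of $\rho$ twisted by $\mu^{-1}$.

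For $\pi$ as in Theorem \ref{main}, each $(\rho_\lambda,\mu_\lambda)$ is polarized and totally odd, with $(\mu_\lambda)$ compatible. Moreover $\rho_\lambda$ is de Rham with distinct Hodge--Tate weights, and its Weil--Deligne representations at all finite places are pure and correspond to $\pi$ \cite[Theorem 2.1.1]{BLGGT14}, \cite{Car14}. In particular $(\ad\rho_\lambda)$ is a compatible system of $G_{F^+}$. A twist of $\pi$ by an algebraic character is conjugate self-dual \cite[\S4.1]{CHT08}.

\begin{theorem}[{\cite[Theorems 4.5.1, 5.5.1]{BLGGT14}}]\label{potaut}
Let $K$ be imaginary CM, $\ell\ge2(m+1)$ and $\zeta_\ell\notin K$. Let $\sigma:G_K\to\GL_m(\ol{\bb Q}_\ell)$ be geometric, polarized and totally odd, with distinct Hodge--Tate weights. Suppose that $\sigma$ is potentially diagonalizable above $\ell$ and that $\ol\sigma|_{G_{K(\zeta_\ell)}}$ is irreducible. Then $\sigma$ lies in a compatible system. It becomes cuspidal automorphic over a CM extension of $K$, which can be taken linearly disjoint from any given finite extension.
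\end{theorem}

Crystalline representations of an unramified extension of $\bb Q_\ell$ with weights in the Fontaine--Laffaille range are potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT14}.

\begin{theorem}[{\cite[Theorem 1.7]{PT15}, \cite[Proposition 5.3.2]{BLGGT14}, \cite{Tho22}}]\label{good}
For $\ell$ in a set of positive density and $\lambda\mid\ell$, the representation $\ol\rho_\lambda|_{G_{F(\zeta_\ell)}}$ is irreducible. For such $\lambda$ one has $H^1_f(F^+,\ad\rho_\lambda)=0$.
\end{theorem}

\subsection{Euler characteristics}

Let $\rho=\rho_\lambda$, and suppose that $H^0(F^+,\ad\rho)=0$. Let $X$ be a geometric representation of $G_{F^+}$ whose Jordan--H\"older factors occur in $\ad\rho$. By purity, the local group $H^1_f$ of $X$ equals $H^1_g$ above $\ell$, and equals $H^1$ at the other places. The Greenberg--Wiles formula reads
\begin{equation}\label{euler}
\dim H^1_f(F^+,X)-\dim H^1_f(F^+,X^\vee(1))=\chi(X),
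\end{equation}
where $\chi(X)=\sum_{w\mid\ell}\dim D_{\mathrm{dR},w}(X)/\mathrm{Fil}^0-\sum_{w\mid\infty}\dim X^{c_w}$.

\section{Reduction to standard representations}\label{sec:red}

In this section we deduce Theorem \ref{main} from the following result, whose proof occupies the rest of the paper.

\begin{theorem}\label{core}
Let $F$ be imaginary CM, let $n\ge5$, and let $\pi$ be as in Theorem \ref{main}. Fix any $\lambda$, and write $\rho=\rho_\lambda=\bigoplus_{i=1}^k\rho_i$ with the $\rho_i$ irreducible. Suppose that:
\begin{enumerate}
\item[(a)] the projective monodromy group of $\rho$ is connected and semisimple, and the weights of $\mf g_\rho$ on $\rho$ have multiplicity one;
\item[(b)] $\mf g_\rho=\prod_i\mf g_{\rho_i}$;
\item[(c)] $\rho_i^c\cong\rho_i^\vee\otimes\mu_\lambda$ for each $i$.
\end{enumerate}
Then $k=1$.
\end{theorem}

\subsection{Complex conjugation at a good prime}

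If $F$ is totally real, base change to an imaginary quadratic extension not contained in $F^\circ$ preserves cuspidality and all the $G_\lambda$. We therefore assume that $F$ is imaginary.

Choose $\lambda_0\mid\ell_0$ as in Theorem \ref{good}, such that Theorem \ref{larsen} holds at $\ell_0$ for the restriction of scalars of $(\rho_\lambda)$ over a suitable finite extension. We take $\ell_0$ large in terms of $n$ and the weight of $\pi$, and prime to the ramification of $\pi$ and of $F^\circ/\bb Q$. Put $\rho=\rho_{\lambda_0}$ and $\mf g=\mf g_\rho$. Let $G$ be the split form of $G_\rho^\circ$. Let $\mf z\subset\ad\rho$ be the commutant of $G_\rho^\circ$. It is spanned by the projectors onto the constituents of $G_\rho^\circ$, which are pairwise non-isomorphic.

Recall that the fixed space of an involution of $\mf g$ has dimension at least the number of positive roots. Equality holds exactly for the \emph{Chevalley involutions}, those which are $-1$ on some Cartan subalgebra. These preserve each simple factor and lie in a single outer class. In any irreducible representation, a Chevalley involution is $X\mapsto-{}^tX$ in a suitable basis.

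\begin{lemma}\label{chev}
Every complex conjugation in $G_{F^+}$ acts on $\mf z$ by $-1$, and on $\mf g$ by a Chevalley involution.
\end{lemma}

\begin{proof}
We have $\chi(\ad\rho)=0$. By Theorem \ref{good} and \eqref{euler}, the Selmer groups of $\ad\rho$ and $\ad\rho(1)$ both vanish. Hence $\chi$ vanishes on the direct summands $\mf z$ and $\mf g$. The Hodge--Tate weights of $\mf z$ are zero, so all $\mf z^{c_w}$ vanish. The Hodge--Tate cocharacters are regular, so the first sum in $\chi(\mf g)$ is $[F^+:\bb Q]$ times the number of positive roots. Each $\mf g^{c_w}$ therefore has the least possible dimension.
\end{proof}

The next lemma is a form of Xia's reduction \cite{Xia19}.

\begin{lemma}\label{count}
The representation $\rho_\lambda$ is irreducible if and only if $G_\lambda^\circ$ and $G$ have the same number of irreducible constituents.
\end{lemma}

\begin{proof}
Write $\rho=\Ind_{G_L}^{G_F}r$ with $r$ strongly irreducible and $L\subset F^\circ$. By Lemma \ref{chev} the field cut out by $\mf z$ is CM, and hence so is $L$. The same lemma shows that the projectors in $\mf z$ are symmetric matrices in the basis of \eqref{pol}. Thus $r$ is polarized and totally odd. It inherits the other hypotheses of Theorem \ref{potaut} from $\rho$. So $r$ lies in a compatible system $(r_\lambda)$, and $\rho_\lambda=\Ind r_\lambda$.

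The two numbers agree exactly when $r_\lambda$ is strongly irreducible. In that case $G_F$ permutes the distinct constituents of $G_\lambda^\circ$ transitively, so $\rho_\lambda$ is irreducible.

Conversely, suppose that $r_\lambda$ is irreducible but not strongly irreducible. Then $G_L$ acts transitively on a set of at least two constituents, so some element fixes none of them. Hence $\tr r_\lambda$ vanishes on a coset of an open subgroup. By Chebotarev's theorem so does $\tr r$. This is impossible, since the image of any open subgroup under $r$ spans the matrix algebra.
\end{proof}

\subsection{A compatible system for each simple factor}

Let $F_1/F$ be cut out by the action of $G_F$ on the Dynkin diagram of $\mf g$. It lies in $F^\circ$. By Lemma \ref{chev} it is CM, and $G_{F_1^+}$ preserves each simple factor $\mf s$ of $\mf g$.

Fix $\mf s$, and choose a representation $\Xi$ of it as follows. In types $A$, $B$, $C$ take the standard representation, regarding $C_2$ as $B_2$. Otherwise take a non-trivial irreducible constituent of $\rho|_{\mf s}$, standard if possible. By triality, $\Xi$ may be regarded as standard unless $\mf s$ is special. Put $m=\dim\Xi$. The Hodge--Tate cocharacters of $\rho$ separate the weights of $\Xi$. In types $A$, $B$, $C$ this is because differences of weights are multiples of roots.

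\begin{lemma}\label{lift}
Let $K^+/F_1^+$ be a finite totally real extension such that $G_{K^+}$ and $G_{F_1^+}$ have the same image in $\Aut(\mf s)$. Let $K/K^+$ be a totally imaginary quadratic extension with $\zeta_{\ell_0}\notin K$, such that $G_K$ preserves the class of $\Xi$. Then the resulting homomorphism $G_K\to\PGL(\Xi)$ has a lift $\sigma$ satisfying the hypotheses of Theorem \ref{potaut}.
\end{lemma}

\begin{proof}
By Lemma \ref{chev}, for each complex conjugation $c$ the identity \eqref{pol} holds projectively in some basis of $\Xi$. A geometric projective representation of a CM field which is conjugate self-dual has a geometric lift $\sigma$ \cite[Theorem 3.2.10]{Pat19}. This lift satisfies \eqref{pol} for a $c$-invariant character $\mu$ of $G_K$. As $\sigma$ has no self-twists, $\mu$ is independent of $c$. The pairings at all infinite places are symmetric, so $\sigma$ is polarized and totally odd.

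Over a completion of $F_1$ above $\ell_0$, the projective representation is crystalline, and so has a crystalline lift \cite[\S3.2]{Pat19}, \cite[Proposition 6.5]{Con11}. The differences of its Hodge--Tate weights are bounded independently of $\ell_0$, so it is potentially diagonalizable. On an open subgroup it differs from $\sigma$ by a crystalline character. Hence $\sigma$ is potentially diagonalizable.

The hyperspecial group of Theorem \ref{larsen} is topologically perfect, so its image in $\Aut(\mf s)$ lies in that of $G_{K(\zeta_{\ell_0})}$. It acts irreducibly on the reduction of $\Xi$ by Steinberg's restriction theorem, since $\ell_0$ is large.
\end{proof}

Apply the lemma over $F_1$, and then apply Theorem \ref{potaut}. We obtain a CM field $K\supset F_1$ and a cuspidal automorphic compatible system $(\sigma_\lambda)$ of $G_K$ with $\sigma_{\lambda_0}=\sigma|_{G_K}$. A compact $\ell_0$-adic Lie group has open Frattini subgroup, so we can choose $K$ without changing the image in $\Aut(\mf s)$.

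Put $\mf s_\lambda=\mf g_{\sigma_\lambda}$. Apply Theorem \ref{serre} to $\sigma_\lambda$ and to $\sigma_\lambda\otimes\sigma_\lambda^\vee$. It shows that $\mf s_\lambda$ has the same rank and weights as $\mf s$, and that the projective monodromy group of $\sigma_\lambda$ is connected and semisimple.

\begin{proposition}\label{classical}
Assume Theorem \ref{core}. If $\mf s$ is not special, then for every $\lambda$ we have $\mf s_\lambda\cong\mf s$, acting by the standard representation.
\end{proposition}

\begin{proof}
The only semisimple subalgebra of $\mf{gl}_m$ of rank $m-1$ is $\mf{sl}_m$. So we may assume that $\mf s$ is $\mf{so}_m$ or $\mf{sp}_m$, with $m\ge5$. Then $\sigma_\lambda\cong\sigma_\lambda^\vee\otimes\nu_\lambda$ for a compatible system of characters $\nu_\lambda$.

\emph{Step 1: the constituents.} The weights are $\pm e_1,\dots,\pm e_r$, together with $0$ if $m$ is odd. An orbit of the Weyl group of $\mf s_\lambda$ has sum zero, so the non-zero orbits have the form $\{\pm e_a:a\in J\}$. A root reflection is a signed permutation, so each root lies in the span of one orbit. Thus $\mf s_\lambda$ is a product indexed by these orbits, and the non-zero weights of a constituent form at most one orbit. This gives (a) and (b) of Theorem \ref{core}. It also shows that $W\cong W^\vee\otimes\nu_\lambda$ for each constituent $W$.

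\emph{Step 2: they are polarized.} For $\gamma\in G_{K^+}\setminus G_K$, the matrix $\sigma_{\lambda_0}(\gamma^2)$ is a multiple of $h^2$, for an isometry $h$. Modulo scalars, these $h$ are Zariski dense in a component of the isometry group. So we can choose a Frobenius element $\gamma$, at a good place prime to $\ell\ell_0$, such that $\sigma_{\lambda_0}(\gamma^2)$ has non-zero trace and at least $m-1$ distinct eigenvalues. The same then holds for $\sigma_\lambda(\gamma^2)$.

Its eigenvalues are permuted by $x\mapsto\mu_\lambda(\gamma^2)/x$ and by $x\mapsto\nu_\lambda(\gamma^2)/x$. Since the trace is non-zero, $\mu_\lambda(\gamma^2)=\nu_\lambda(\gamma^2)$. Hence $\gamma^2$ has the same eigenvalues on $W$ and on $W'=(W^c)^\vee\otimes\mu_\lambda$. If $W'\not\cong W$, then $\dim W\ge2$, because at most one constituent is a character. There would then be at most $m-2$ distinct eigenvalues. So (c) holds.

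By Theorem \ref{core}, $\sigma_\lambda$ is irreducible. Thus $\mf s_\lambda$ is an irreducible subalgebra of maximal rank in $\mf{so}_m$ or $\mf{sp}_m$, and so equals one of them.

\emph{Step 3: the sign.} Choose a totally imaginary quadratic extension $K'\neq K$ of $K^+$ with $\zeta_{\ell_0}\notin K'$. Lemma \ref{lift} and Theorem \ref{potaut} give a compatible system $(\sigma'_\lambda)$ of $G_{K'}$. Over $KK'$ it is the twist of $(\sigma_\lambda)$ by an algebraic Hecke character.

Let $\gamma\in G_{K'}\setminus G_K$, and scale $\sigma'_\lambda(\gamma)$ to an isometry $h$. The operators $\Ad h$ and $(\ad\sigma_\lambda)(\gamma)$ agree on $\mf s_\lambda$. They therefore differ by $X\mapsto-X^\dagger$, where $\dagger$ is the adjoint for the form preserved by $\mf s_\lambda$. It follows that
\[
\tr(\ad\sigma_\lambda)(\gamma)=\eta_\lambda\tr(h^2),
\]
with $\eta_\lambda=1$ in the symplectic case and $\eta_\lambda=-1$ in the orthogonal case.

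By compatibility, the Zariski closure of the set of pairs $(\det(X-\Ad h),\eta_\lambda\tr h^2)$ is independent of $\lambda$. It consists of the same pairs with $h$ running over a whole component of the isometry group. Indeed this larger set is closed, since the squares of the eigenvalues of $h$ are eigenvalues of $\Ad h$.

If some $\mf s_\lambda$ is symplectic, then $h=1$ shows that the closure contains $((X-1)^{m^2},m)$. Whenever $\Ad h$ is unipotent we have $\tr h^2=m$. Hence $\eta_{\lambda'}=1$ for every $\lambda'$.
\end{proof}

\begin{lemma}\label{special}
If $\mf s$ is special, then under any linear identification of the weights of $\sigma_\lambda$ with those of $\Xi$, the roots of $\mf s_\lambda$ form a closed subsystem of the roots of $\mf s$.
\end{lemma}

\begin{proof}
The linear symmetry group of the weights of $\Xi$ is the Weyl group of $\mf s$. This is clear for $G_2$. In the other cases of Lemma \ref{multfree}, the roots are the shortest differences of distinct weights, and no non-trivial diagram automorphism fixes $\Xi$.

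The reflection in a root $\alpha$ of $\mf s_\lambda$ is therefore the reflection in a root $\alpha_0$ of $\mf s$. It moves some weight by exactly $\alpha_0$, so $\alpha_0\in\bb Z\alpha$. Also $\alpha$ is a difference of weights, so it lies in the root lattice of $\mf s$. Hence $\alpha=\pm\alpha_0$.

Subsystems of a simply laced system are closed. In $G_2$ the only non-closed subsystem is the set of short roots. It cannot occur, since the adjoint representation of $\mf{sl}_3$ has dimension $8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{core}]
Write $\mf g=\prod_{j\ge1}\mf s_j$, and let $(\sigma_{j,\lambda})$ be the systems constructed above. Over a common number field, let $\widetilde G_\lambda$ be the identity component of the monodromy group of
\[
\rho_\lambda\oplus\bigoplus_j\sigma_{j,\lambda}^{\oplus2^j}.
\]
Theorem \ref{serre} identifies the maximal tori of these groups, their derived subtori, and the weights. The binary expansion of the multiplicity of a weight records which summands contain it. So the weights of each summand are matched.

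The semisimple ranks of $\widetilde G_\lambda$, of $\mf g_{\rho_\lambda}$, of the monodromy of $\bigoplus_j\sigma_{j,\lambda}$ and of $\prod_j\mf s_{j,\lambda}$ agree at $\lambda_0$, and hence at $\lambda$. A subalgebra of full rank in $\prod_j\mf s_{j,\lambda}$ which surjects onto each factor is the whole product. So the derived Lie algebra of $\widetilde G_\lambda$ is $\prod_j\mf s_{j,\lambda}$.

For non-special $\mf s_j$, Proposition \ref{classical} describes the roots of $\mf s_{j,\lambda}$ independently of $\lambda$. They are the differences of distinct weights of $\sigma_{j,\lambda}$, omitting differences of opposite weights in the orthogonal case. For special $\mf s_j$ we use Lemma \ref{special}. The coroots are determined by the roots and the derived torus.

Thus $\widetilde G_\lambda$ has the root datum of a subgroup of maximal rank in $\widetilde G_{\lambda_0}$ containing the non-special factors. The resulting isomorphism matches the characters of the two $n$-dimensional representations. This proves (1). Part (3) follows from (1) and Lemma \ref{multfree}.

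If $H_\lambda\ne G$, then by the theorem of Borel and de Siebenthal $H_\lambda$ centralizes a non-central element of $G$. So it has more irreducible constituents than $G$. Part (2) now follows from Lemma \ref{count}.
\end{proof}

\section{Deformations with auxiliary ramification}\label{sec:def}

From now on we are in the situation of Theorem \ref{core}, and we assume for a contradiction that $k\ge2$. We write $p$ for the residue characteristic of $\lambda$. We work over a finite extension $E/\bb Q_p$ with ring of integers $\mc O$, and enlarge $E$ whenever convenient.

By (a), the $\rho_i$ stay irreducible and pairwise non-isomorphic on every subgroup of finite index. In particular no restriction of $\rho$ has a self-twist. So solvable CM base change preserves cuspidality, as well as (a)--(c).

\subsection{Taylor--Wiles data}

\begin{lemma}\label{bc}
We may assume the following.
\begin{enumerate}
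\item $\pi^c\cong\pi^\vee$, $F^+\ne\bb Q$, and $F/F^+$ is unramified at all finite places.
\item The places above $p$ and the ramified places of $\pi$ are split over $F^+$.
\item Let $\omega$ be the number of roots of unity in $F$. For some ideal $\mf b$, the class of $(\mf b/\ol{\mf b})^\omega$ has order divisible by $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two conditions are arranged by twisting and solvable base change \cite[\S4.1]{CHT08}. Now take a prime $l\equiv1\bmod 2p^e$ which splits completely in $F$. Let $F'$ be the compositum of $F$ with the real subfield of $\bb Q(\zeta_l)$ of degree $p^e$, and let $\mf b\mid l$ be a prime of $F'$. The number $\omega'$ of roots of unity in $F'$ has the same $p$-part as $\omega$.

Suppose that $(\mf b/\ol{\mf b})^r=(x)$. Then $\Gal(F'/F)$ multiplies $x/\ol x$ by roots of unity, so $(x/\ol x)^{\omega'}\in F$. Taking valuations at $\mf b$ gives $p^e\mid 2r\omega'$. For large $e$ we may therefore replace $F$ by $F'$.
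\end{proof}

Let $S$ consist of the infinite places of $F^+$, the places in (2), and one further split place $w_0$. Call $\sigma\in G_{F,S}$ \emph{regular} if it fixes $\mu_{p^\infty}$ and no ratio of two eigenvalues of $\rho(\sigma)$ is a root of unity. Only finitely many roots of unity can occur as such ratios. So by (a), the regular elements in any non-empty open subset of $\Gal(F_S/F(\mu_{p^\infty}))$ are Zariski dense in the projective monodromy group.

A \emph{Taylor--Wiles datum} is a finite set $Q$ together with, for each $v\in Q$:
\begin{itemize}
\item a regular element $\sigma_v$, and an ordering $\alpha_{v,1},\dots,\alpha_{v,n}$ of the eigenvalues of $\rho(\sigma_v)$;
\item a sequence of places $v_N$ of $F$, split over $F^+$ and not above $S$, with $q_{v_N}\equiv1\bmod p^N$ and $\mathrm{Frob}_{v_N}\to\sigma_v$.
\end{itemize}
We require the places in $Q_N=\{v_N:v\in Q\}$ to have distinct residue characteristics. By Chebotarev's theorem, any finite list of regular elements can be used. Put $s=n\cdot\#Q$.

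Fix a non-principal ultrafilter $\mc U$ on $\bb N$. ``For most $N$'' will mean for $N$ in a member of $\mc U$. Let $L/F^+$ be a finite Galois extension, unramified outside $S$ and containing $F(\mu_{2p})$, such that $\rho(G_L)$ is pro-$p$. Let $\Gamma_N^+$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L$ unramified outside $S\cup Q_N$. By class field theory, these groups have boundedly many generators.

Let $\Gamma^+$ be the topologically finitely generated profinite group such that
\[
\Hom(\Gamma^+,A)=\textstyle\prod_{\mc U}\Hom(\Gamma_N^+,A)
\]
for finite groups $A$. It is a quotient of $\prod_{\mc U}\Gamma_N^+$. Let $\Gamma\subset\Gamma^+$ be the subgroup of index two defined by $F$, so that $\mc G=\prod_{\mc U}G_F$ surjects onto $\Gamma$.

The decomposition groups at $S$ map continuously to $\Gamma^+$. Frobenius lifts and generators of tame inertia at the $v_N$ define commuting elements $\phi_v,t_v\in\Gamma$. Killing the conjugates of the $t_v$ gives the group $\Gamma_\emptyset^+$ attached to $Q=\emptyset$, which is a quotient of $G_{F^+,S}$.

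\begin{lemma}\label{kappa}
There is a regular element $\sigma$ with the following property. If $\sigma$ is one of the $\sigma_v$, then there is a surjection $\kappa:\Gamma\to\bb Z_p$, unramified at $S$, such that $\kappa^c=-\kappa$ and $\kappa(t_v)\in p\bb Z_p$ for all $v\in Q$.
\end{lemma}

\begin{proof}
Let $h$ be the class number of $F$ and $h_p$ its $p$-part. For an ideal $\mf c$, write $\mf c^h=(x)$ and put $\xi(\mf c)=x/\ol x$. This is well defined up to roots of unity.

By Kummer theory, the kernel of $F^\times/h_p\to F(\mu_{p^\infty})^\times/h_p$ is killed by $\omega$. If $\xi(\mf b)$ lay in this kernel, then $(\mf b/\ol{\mf b})^{\omega h/h_p}$ would be principal, contrary to Lemma \ref{bc}. So some regular $\sigma$ moves an $h_p$-th root of $\xi(\mf b)$. Note that this root lies in $F_S$.

Suppose that $\sigma=\sigma_v$, and choose surjections $\log_N:k(v_N)^\times\to\bb Z/p^N$. Then $\mf c\mapsto\omega\log_N\xi(\mf c)$ is an anti-invariant ray class character modulo $v_N\ol v_N$. Its values on principal ideals, and so on inertia groups, are divisible by $\omega h$. For large $N$ its value at $\mf b$ is not. Pass to the limit and divide by the appropriate power of $p$.
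\end{proof}

\subsection{Selmer groups}

Fix a complex conjugation $c$. By (c), we can choose a basis adapted to $\bigoplus\rho_i$ in which \eqref{pol} holds. As a representation of $G_{F^+}$,
\[
\ad\rho=\mf d\oplus\bigoplus_\alpha\mf n_\alpha,\qquad
\mf d=\bigoplus_i\mathrm{End}(\rho_i),\qquad
\mf n_{\{i,j\}}=\Hom(\rho_i,\rho_j)\oplus\Hom(\rho_j,\rho_i).
\]
Here $\alpha$ runs over unordered pairs. We have $H^0(F^+,\ad\rho)=0$. Since the Hodge--Tate weights are distinct, $\chi(\mf d)=\chi(\mf n_\alpha)=0$. By (a) and (b), the $G_F$-modules $\Hom(\rho_i,\rho_j)$ with $i\neq j$ are irreducible and non-trivial under $\mf g_\rho$, and those belonging to different $\alpha$ are non-isomorphic.

Let $X$ be a de Rham representation of $\Gamma^+_\emptyset$ which is a successive extension of $\mf d$ and the $\mf n_\alpha$. Let $H_Q(X)\subset H^1(\Gamma^+,X)$ be the space of classes which are de Rham above $p$. There is an exact sequence
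\begin{equation}\label{PT}
0\to H^1_f(F^+,X)\to H_Q(X)\to\bigoplus_{v\in Q}X^{\sigma_v}\to H^1_f(F^+,X^\vee(1))^\vee .
\end{equation}
Up to a non-zero constant, the last map sends $x\in X^{\sigma_v}$ to $y\mapsto\langle x,y(\sigma_v)\rangle$.

To obtain \eqref{PT}, choose a lattice $X_0$. Write down the Poitou--Tate sequence for $X_0/p^r$ which compares the Bloch--Kato conditions with those relaxed at $Q_N$. For fixed $r$ and large $N$ the local terms are $(X_0/p^r)^{\sigma_v}$, and all terms have bounded order. Take the limit along $\mc U$, then the inverse limit over $r$, and invert $p$.

Call $Q$ \emph{sufficient} for $X$ if the last map in \eqref{PT} is onto. In that case $\dim H_Q(X)=\sum_v\dim X^{\sigma_v}$, by \eqref{euler}. Sufficiency passes to larger data. It also passes to quotients $X'$ of $X$, because $H^1_f(F^+,X'^\vee(1))$ injects into $H^1_f(F^+,X^\vee(1))$.

Put $H_\alpha=H^1_f(F^+,\mf n_\alpha)$ and $h_\alpha=\dim H_\alpha$. Regular elements have no fixed vectors in $\mf n_\alpha$, so $H_Q(\mf n_\alpha)=H_\alpha$. A cocycle $b$ with values in $\mf n_\alpha$ defines an extension of $\mf d$ by $\mf n_\alpha$, through
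\[
\gamma\cdot(x,y)=(\gamma x,\ \gamma y+[b(\gamma),\gamma x]).
\]
For $b\in H_\alpha$ this extension is de Rham, being a subquotient of the adjoint of the first-order deformation defined by $b$. Using bases $(b_{\alpha,a})_a$ of all the $H_\alpha$ at once, we get an extension $\mc X$ of $\mf d$ by $\bigoplus_\alpha\mf n_\alpha^{h_\alpha}$.

\begin{lemma}\label{suff}
There is a Taylor--Wiles datum which is sufficient for $\mc X$.
\end{lemma}

\begin{proof}
We first show that the spaces $\mc X^\sigma$, for $\sigma$ regular, span $\mc X$. Their span is a subrepresentation. It surjects onto $\mf d$, because $\mc X^\sigma\cong\mf d^\sigma$ contains $\rho(\sigma)$, and these matrices span $\mf d$.

If the span were proper, there would be a $G_F$-map $f:\mc X\to W=\Hom(\rho_i,\rho_j)$ which is non-zero on $\mf n_\alpha^{h_\alpha}$, where $\alpha=\{i,j\}$. Write $\mf n_\alpha=W\oplus W'$. Let $\iota:W'\to W$ be a $G_F$-isomorphism if there is one, and zero otherwise. On the $a$-th copy of $\mf n_\alpha$, the map $f$ has the form $(w,w')\mapsto c_aw+c_a'\iota w'$. Let $x$ be the $W$-component of $\sum c_ab_{\alpha,a}$, and let $x'$ be the $W'$-component of $\sum c'_ab_{\alpha,a}$. If $\tau\in G_F$ acts trivially on $\ad\rho$, then $f\circ(\tau-1)=0$. That is,
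\[
[x(\tau),d]+\iota[x'(\tau),d]=0\qquad(d\in\mf d).
\]
Taking for $d$ the projector onto $\rho_i$ gives $x(\tau)=\iota x'(\tau)$. Taking $d\in\mf g_\rho$, which commutes with $\iota$, then shows that $x(\tau)$ is $\mf g_\rho$-invariant. So $x(\tau)=\iota x'(\tau)=0$.

The image of $G_F$ on $\ad\rho$ has semisimple Lie algebra, so its $H^1$ with coefficients in $W$ vanishes. The classes of $x$ and $\iota x'$ are therefore zero. By Shapiro's lemma $c_a=0$ and $c'_a\iota=0$ for all $a$, which is a contradiction.

Now let $0\ne y\in H^1_f(F^+,\mc X^\vee(1))$, and let $M/F$ be cut out by $\mc X$, $\ad\rho$ and $\epsilon$. The image of $G_F$ on $\mc X\oplus\ad\rho$ has perfect Lie algebra, so $\epsilon$ does not factor through it. Hence a central element of $\Gal(M/F^+)$ acts on $\mc X^\vee(1)$ by a scalar other than $1$. It follows that $y(\tau)\neq0$ for some $\tau\in G_M$.

By the first part, $\langle x,y(\tau)\rangle\ne0$ for some regular $\sigma$ and some $x\in\mc X^\sigma$. Then $x$ pairs non-trivially with $y(\sigma)$ or with $y(\tau\sigma)$, and $\tau\sigma$ is also regular. So finitely many regular elements detect all $y$.
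\end{proof}

We fix from now on a datum $Q$ with $\#Q\ge2$ which satisfies Lemmas \ref{kappa} and \ref{suff}. Then $Z=H_Q(\mf d)$ has dimension $s$.

\subsection{The deformation ring}

Define an anti-involution of the group algebra of $\Gamma$ by $\gamma^*=\epsilon(\gamma)^{1-n}(c\gamma c)^{-1}$. Consider continuous lifts $\rho_A:\Gamma\to\GL_n(A)$ of $\rho$ to Artinian local $E$-algebras, which are de Rham above $p$ and satisfy $\rho_A(\gamma^*)={}^t\rho_A(\gamma)$. We take them up to conjugation by orthogonal matrices congruent to $1$. Since $H^0(\Gamma^+,\ad\rho)=0$, they are classified by a complete Noetherian local $E$-algebra $R$, with tangent space
\[
H_Q(\ad\rho)=Z\oplus\bigoplus_\alpha H_\alpha .
\]

The group $\Sigma=\{\pm1\}^k$ of block scalar matrices acts on $R$. It fixes $Z$, and acts on the $H_\alpha$ by distinct non-trivial characters, which we also denote by $\alpha$. Choose a $\Sigma$-equivariant minimal presentation of $R$. The quadratic parts of the relations define an equivariant, vector-valued, symmetric bilinear form $\beta$ on the tangent space. We have $\beta(x,y)=0$ exactly when some deformation over $E[t,t']/(t^2,t'^2)$ has linear term $tx+t'y$.

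\begin{lemma}\label{rank}
Let $b=\sum_{\alpha\in I}b_\alpha$ with $0\ne b_\alpha\in H_\alpha$. Then $\{z\in Z:\beta(z,b)=0\}$ has codimension at least $\sum_{\alpha\in I}h_\alpha$ in $Z$.
\end{lemma}

\begin{proof}
Let $X_b$ be the extension of $\mf d$ by $\bigoplus_{\alpha\in I}\mf n_\alpha$ defined by $b$. It is a quotient of $\mc X$, so $\dim H_Q(X_b)=s$. The kernel of $H_Q(X_b)\to Z$ contains $\bigoplus_{\alpha\in I}H_\alpha$. It is therefore enough to show that $z$ lifts to $H_Q(X_b)$ when $\beta(z,b)=0$.

Such a $z$ lifts to a de Rham class with values in $\ad\rho\oplus t\ad\rho$, the adjoint of the first-order deformation $b$. After a change by a coboundary, the cocycle takes values in the submodule $\mf d\oplus t\ad\rho$. This submodule has $X_b$ as a quotient.
\end{proof}

\begin{proposition}\label{ring}
\begin{enumerate}
\item $\dim R\le s$.
\item Let $B$ be a power series ring in $s$ variables over $E$. Let $f:R\to B$ be a local homomorphism whose tangent map, followed by the projection to $Z$, is bijective. Then the corresponding representation is reducible over an algebraic closure of $\operatorname{Frac}B$.
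\end{enumerate}
\end{proposition}

\begin{proof}
(1) A point $z+b$ of the tangent cone satisfies $\beta(z+b,z+b)=0$. The term $\beta(z,z)$ is $\Sigma$-invariant and $\beta(z,b)$ has no invariant component. So this equation determines $\beta(z,b)$ in terms of $b$. The vectors $b$ with support $I$ form a variety of dimension at most $\sum_Ih_\alpha$. By Lemma \ref{rank}, for each of them $z$ lies in an affine space of dimension at most $s-\sum_Ih_\alpha$.

(2) Using $z\in Z$ as coordinates on $B$, the map $f$ is given by a power series $b(z)$ with values in $\bigoplus H_\alpha$. If $b=0$, then $f$ is $\Sigma$-invariant. The representation then has a non-scalar endomorphism, and we are done. Otherwise replace $b$ by its leading form, of degree $r\ge1$.

Suppose that $r\ge2$. In degree $r+1$, the relations of character $\alpha$ give $\beta(z,b_\alpha(z))=0$. Choose $\alpha$ with $b_\alpha\ne0$. Then a general $z$ lies in $\bigcup_{[x]\in\bb P(H_\alpha)}\ker\beta(\cdot,x)$. By Lemma \ref{rank} this set has dimension at most $s-1$, a contradiction.

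Suppose that $r=1$. For all $z,z'\in Z$ and all $\alpha$ we then have
\begin{equation}\label{quad}
\beta(z,b_\alpha(z'))+\beta(z',b_\alpha(z))+\beta(b(z),b(z'))_\alpha=0 .
\end{equation}
Let $I=\{\alpha:b_\alpha\ne0\}$. For general $z'$ and $z\in\ker b$, we get $\beta(z,b(z'))=0$. By Lemma \ref{rank}, $b$ maps $Z$ onto $\bigoplus_IH_\alpha$.

So we may fix $\alpha\in I$ and choose $z'$ such that $x=b(z')$ is a non-zero element of $H_\alpha$. The last term of \eqref{quad} now vanishes by $\Sigma$-equivariance. Hence $\beta(\cdot,x)$ kills both $z'$ and $\ker b_\alpha$. These span a subspace of codimension $h_\alpha-1$, contrary to Lemma \ref{rank}.
\end{proof}

\section{Taylor--Wiles families}

\subsection{Two unitary groups}

Choose $a\in F^+$ which is negative at the real place of $c$ and positive at the others. Let $\mathbf G_0$ and $\mathbf G_1$ be the unitary groups of the identity matrix and of $J=\operatorname{diag}(a,a,1,\dots,1)$. They are quasi-split and isomorphic at all finite places. We identify their finite adelic points, and identify both with $\GL_n$ at split places.

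For a neat level $U$, let $Y_0(U)$ be the finite double coset space of $\mathbf G_0$, and let $Y_1(U)$ be the Shimura variety of $\mathbf G_1$ over $F$. The latter is smooth and projective of dimension $d=2(n-2)$. Let $\mc L$ be the $\mc O$-local system given by the weight of $\pi$. For $Y_1$, cohomology means \'etale cohomology over $\ol F$. We use the following known results.

\begin{theorem}\label{unitary}
Suppose that $U$ is hyperspecial at all inert places.
\begin{enumerate}
\item The spherical Hecke operators at split places act semisimply on $H^*(Y_i(U),\mc L)\otimes\ol{\bb Q}_p$. Each eigensystem comes from an isobaric representation $\Pi$ of $\GL_n(\bb A_F)$. The associated semisimple representation $r_\Pi$ satisfies $r_\Pi^c\cong r_\Pi^\vee\otimes\epsilon^{1-n}$, is de Rham with the Hodge--Tate weights of $\rho$, and satisfies local-global compatibility up to semisimplification at split places. It is reducible unless $\Pi$ is cuspidal.
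\item Let $\Pi$ be cuspidal, conjugate self-dual, of the weight of $\pi$, and unramified at inert places. Its eigenspace for $Y_0$ is $\bigotimes_w\Pi_w^{U_w}$, over the split places $w$ of $F^+$. Its eigenspace for $Y_1$ consists of $\binom n2$ copies of this Hecke module, in degree $d$.
\item For the appropriate choice between the Shimura datum and its conjugate, the eigenvalues of $\gamma\in G_F$ on the $\Pi$-eigenspace for $Y_1$ are among those of $\epsilon(\gamma)\wedge^2r_\Pi(\gamma)$.
\item Let $\vartheta$ be the automorphism $x\mapsto\ol x$ of $\mathbf G_1$. The $c$-conjugate of $Y_1(U)$ is isomorphic over $F$ to $Y_1(\vartheta U)$, compatibly with Hecke correspondences.
\end{enumerate}
\end{theorem}

Parts (1) and (2) follow from base change and multiplicity one \cite[Corollaire 5.3, Th\'eor\`emes 5.4, 5.9]{Lab11} (see also \cite{KMSW14}) and Matsushima's formula. Part (3) is the Eichler--Shimura relation at split primes \cite{Wed00,Lee22,DvHKZ26}, combined with Chebotarev's theorem. Part (4) holds because $\vartheta$ carries the Shimura datum to its complex conjugate \cite{MS81}.

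Let $U$ be the stabilizer of a self-dual lattice at inert places, and the newvector level of $\pi$ at split places. Then $\pi$ contributes a single line for $Y_0$. Shrink $U_{w_0}$ to a principal congruence subgroup, so as to get a neat normal subgroup $U'\subset U$.

Let $\Delta_N$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v_N)^\times)^n$. Let $U_N\subset U'$ be the kernel of the map to $\Delta_N$ from the group of upper triangular Iwahori level at $Q_N$. Put
\[
\Lambda=\mc O[[y_{v,i}]],\qquad \mf a=(y_{v,i}),\qquad B=E[[y_{v,i}]]\qquad(v\in Q,\ 1\le i\le n).
\]
Our generators of tame inertia give surjections $\Lambda\to\mc O[\Delta_N]$, which send $1+y_{v,i}$ to a generator of the corresponding factor.

Use the double cosets of diagonal matrices which contract the lower unipotent subgroup to define the Bernstein operators $u_{v,1},\dots,u_{v,n}$ at $v_N$. With the usual normalization by powers of $q_{v_N}$, local-global compatibility gives on each eigenspace
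\begin{equation}\label{lgc}
\det\bigl(X-r_\Pi(\phi_v^{j}t_v^{l})\bigr)=\prod_{i=1}^n\bigl(X-u_{v,i}^{j}(1+y_{v,i})^{l}\bigr).
\end{equation}

\subsection{Patching}

Let $C=(C_N)$ be a sequence of complexes of finite free $\mc O[\Delta_N]$-modules, in a fixed finite range of degrees. Let $A$ be a finitely generated module over a complete Noetherian local $\Lambda$-algebra with maximal ideal $\mf m$ and finite residue field. Put
\[
C(A)=\varprojlim_r\ \textstyle\prod_{\mc U}\,(C_N\otimes_\Lambda A/\mf m^rA).
\]
A choice of bases identifies each term of $C(A)$, functorially in $A$, with the continuous $A$-valued functions on a profinite set. In particular $A\mapsto C(A)$ is exact.

For $j\ge1$ these sequences form a $B/\mf a^j$-linear category $\mc K_j$, in which the morphisms from $C$ to $C'$ are
\[
H^0\bigl(\Hom^\bullet(C,C')(\Lambda/\mf a^j)\bigr)[1/p].
\]
It has duals and a unit $\mathbf 1=(\mc O[\Delta_N])$. The alternating traces of matrices define a trace with values in $B/\mf a^j$. Homotopies lift, so an endomorphism which vanishes in $\mc K_1$ is nilpotent in $\mc K_j$.

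The group $\Delta_N$ acts freely on $Y_i(U_N)$. So $R\Gamma(Y_i(U_N),\mc L)$ is represented by such a sequence $C_i$, on which Hecke operators act up to homotopy. On $C_1$, so does $\mc G$.

\begin{proposition}\label{patch}
There are compatible idempotents $e_j$ on $C_0$ and $C_1$ in $\mc K_j$, with images $\mathbf 1$ and $\mathbf 1[-d]^{\binom n2}$. On both complexes, $e_j$ is given by the same polynomial over $E$ in finitely many spherical operators, the $u_{v,i}$ and the elements of $U/U'$.
\end{proposition}

\begin{proof}
We begin in $\mc K_1$, where the level is Iwahori at $Q_N$; compare \cite[\S3]{NT23}. Since $q_{v_N}\to1$, the Iwahori--Hecke algebras act through the skew group ring $E[u^{\pm1}]\rtimes W$, where $W=S_n^Q$. The averaging idempotent of $W$ has image $H^*(Y_i(U'),\mc L)[1/p]$, a finite sum of shifts of $\mathbf 1$.

Put $\delta=\prod_v\prod_{i\ne i'}(u_{v,i}-u_{v,i'})$. After inverting $\delta$, the ring $E[u^{\pm1}]$ is Galois over its invariants. So a power of $\delta$ lies in the two-sided ideal generated by the averaging idempotent. Thus:
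\begin{equation}\label{old}
\text{a power of $\delta$ is a sum of maps which factor through level $U'$.}
\end{equation}
By Galois descent, the part of the cohomology on which $\delta$ is invertible is
\[
H^*(Y_i(U'),\mc L)[1/p,1/\delta]\otimes_{E[u^{\pm1}]^W}E[u^{\pm1}].
\]
Consider the $U$-invariants in the generalized eigenspace of $\pi$ and $u_{v,i}=\alpha_{v,i}$. By Theorem \ref{unitary}(2) this space has dimension $1$ for $C_0$, and has dimension $\binom n2$ and lies in degree $d$ for $C_1$. Choose a polynomial $e$, divisible by the power of $\delta$ in \eqref{old}, which acts on cohomology as the projector onto this space. Since $e$ factors through a sum of shifts of $\mathbf 1$, we have $(e^2-e)e=0$ in $\mc K_1$. Then $e_1=e^2$ is an idempotent with the required images.

By nilpotence, a polynomial in $e_1$ gives an idempotent $e_j$ in $\mc K_j$. Filter by powers of $\mf a$. This shows that the $e_j$-part of the cohomology of $C_i(\Lambda/\mf a^j)[1/p]$ lies in one degree, and surjects onto the $e_1$-part. The same holds for the dual complex. So the inclusion and projection for $e_1$ lift to maps $\iota$ and $\varpi$ in $\mc K_j$, with $e_j\iota=\iota$ and $\varpi e_j=\varpi$. We can normalize them so that $\varpi\iota=1$. Then $e_j-\iota\varpi$ is both idempotent and nilpotent, and so is zero.
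\end{proof}

In the limit over $j$ we get free $B$-modules $\mc H_0$ and $\mc H_1$, of ranks $1$ and $\binom n2$. Let $\mathbf T$ be the ultraproduct of the abstract $\Lambda$-algebras of spherical operators at split places outside $S\cup Q_N$. It acts on $\mc H_0$ by a character $\theta:\mathbf T\to B$, and $\mathbf T[\mc G]$ acts on $\mc H_1$. For an element $t$ of these algebras,
\begin{equation}\label{trace}
\tr(t\mid\mc H_i)\equiv\tr(te_j\mid C_i)\pmod{\mf a^j}.
\end{equation}
The right side is a linear combination of limits of traces in $\mc O[\Delta_N]$. These can be computed on rational cohomology.

\begin{lemma}\label{pairing}
There is a perfect $B$-bilinear pairing on $\mc H_1$ for which the adjoint of $\gamma\in\mc G$ is $\epsilon(\gamma)^{-d}(c\gamma c)^{-1}$.
\end{lemma}

\begin{proof}
At split places $\vartheta(x)=J^{-1}\,{}^tx^{-1}J$. So $\vartheta$ carries $\mc L$ to $\mc L^\vee$, up to an isogeny independent of $N$. Newvector levels are conjugate to their transposes, and self-dual lattices at an inert place form one orbit. Hence a fixed adelic element, trivial at almost all places, conjugates $\vartheta U'\subset\vartheta U$ to $U'\subset U$.

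At $v_N$, for large $N$, $\vartheta$ carries the level group $I$ to ${}^tI$. The correspondence $[I\cdot{}^tI]$ is invertible over $\mc O$, since up to a permutation matrix it is the Hecke operator of the longest Weyl element. Composing these maps with Theorem \ref{unitary}(4) and Poincar\'e duality gives compatible isomorphisms $C_1\cong C_1^\vee[-2d]$, with the stated behaviour under $\mc G$.

It remains to see that these isomorphisms are $\Lambda$-linear and that $e_j$ is self-adjoint. Both $\vartheta$ and duality invert diagonal matrices, so spherical operators are self-adjoint. So is the average over $U/U'$. If $x$ is diagonal and contracts the lower unipotent subgroup, the Iwahori factorization gives
\[
[I\cdot{}^tI]\,[{}^tI\,x^{-1}\,{}^tI]=[I\,x^{-1}I]\,[I\cdot{}^tI],
\]
both sides being the same multiple of $[I\,x^{-1}\,{}^tI]$. This deals with $\Lambda$ and the $u_{v,i}$.
\end{proof}

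\subsection{The Galois representation of the family}

Let $M_N$ be the localization of $H^0(Y_0(U_N),\mc L)$ at the maximal ideal of $\ol\rho$, and let $\bb T_N$ be the image of the spherical $\Lambda$-algebra on it. The sequence $M=(M_N)$ is a summand of $C_0$ which contains the image of each $e_j$. The ring $\bb T_N$ carries a determinant of $G_F$ in the sense of \cite{Che14}, and is generated over $\Lambda$ by the coefficients of its characteristic polynomials.

These determinants factor through groups with boundedly many generators. Pull them back to one finitely generated free profinite group, whose pseudodeformation ring is Noetherian \cite{Che14}. For most $N$ we obtain surjections
\[
P=\Lambda[[X_1,\dots,X_g]]\to\bb T_N,
\]
with $g$ independent of $N$. Let $\mf J_N$ be the kernels. Let $\mf J$ be the ideal of those $f$ such that, for every $r$, we have $f\in\mf J_N+\mf m_P^r$ for most $N$. Put $\bb T=P/\mf J$. This ring is a quotient of $\mathbf T$. It carries a continuous determinant of $\Gamma$, whose coefficients generate it topologically over $\Lambda$. Its trace $T$ satisfies $T(\gamma^*)=T(\gamma)$.

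The image of $\theta$ modulo $\mf a^j$ preserves a lattice, so it is a finite $\mc O$-algebra. It is a quotient of $\prod_{\mc U}\bb T_N$, a local ring with finitely generated maximal ideal and completion $\bb T$. Hence $\theta$ factors through $\bb T$. Let $\widehat{\bb T}$ be the completed local ring of $\bb T$ at the kernel of $\theta\bmod\mf a$. Then $B$ is a quotient of $\widehat{\bb T}$.

By \eqref{lgc}, $\theta(T(\phi_v^jt_v)-T(\phi_v^j))\equiv\sum_i\alpha_{v,i}^jy_{v,i}\pmod{\mf a^2}$. The $\alpha_{v,i}$ are distinct for each $v$, so
\begin{equation}\label{gen}
\text{the elements $\theta(T(\gamma))$ generate $B$ topologically.}
\end{equation}

\begin{lemma}\label{rep}
Let $A$ be a domain which is a quotient of $\widehat{\bb T}$, and put $\mc A=A[\Gamma]/\ker T$. There are self-adjoint idempotents $\varepsilon_1,\dots,\varepsilon_n\in\mc A$, a domain $A'$ finite over $A$, and a deformation $\rho':\mc A\to M_n(A')$ of $\rho$ with trace $T$, such that the $\rho'(\varepsilon_a)$ are the diagonal matrix units and
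\begin{equation}\label{square}
\rho'_{ab}(x)^2=T(\varepsilon_ax\varepsilon_bx^*)\in A\qquad(x\in\mc A).
\end{equation}
It is classified by a finite homomorphism $R\to A'$. Consequently $\dim\widehat{\bb T}\le s$.
\end{lemma}

\begin{proof}
The algebra $\bb T[\Gamma]/\ker T$ is finite over $\bb T$ \cite[Proposition 3.6]{WE18}, so $\mc A$ is finite over $A$. It surjects onto $\mf d$. Lift a diagonal matrix with distinct entries to a self-adjoint element of $\mc A$. By Hensel's lemma its eigenprojectors $\varepsilon_a$ lie in $\mc A$.

Over an algebraic closure of $\operatorname{Frac}A$, the function $T$ is the trace of a semisimple representation, in which the $\varepsilon_a$ have rank one. Each irreducible constituent is determined by the $\varepsilon_a$ which act non-trivially on it, so it is stable under $*$. On it, $*$ is the adjoint for a diagonal form. In an orthonormal eigenbasis we get $\rho'(x^*)={}^t\rho'(x)$, and hence \eqref{square}. The entries therefore generate a finite $A$-algebra $A'$. By \eqref{square}, the reduction of $\rho'$ factors through $\mf d$, and equals $\rho$ after we change the signs of some basis vectors.

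We check the condition at $p$. The module $\bb T[\Gamma]/\ker T$ is the span of the translates of the function $T$. It is the inverse limit of the corresponding finite modules of functions with values in $\bb T/\mf m^r$. For most $N$, each of these is a subquotient of a lattice in a sum of representations $r_\Pi$. The level at $p$ is fixed, so all the $r_\Pi$ become semistable over fixed extensions of the $p$-adic completions of $F$, with fixed weights. A representation whose reductions modulo all powers of $p$ are subquotients of semistable lattices with bounded weights is semistable \cite{Liu07}. So the Artinian quotients of $\rho'$ are continuous and de Rham.

By \eqref{lgc} the $y_{v,i}$ are integral over the algebra of traces. Hence $A'$ is finite over $R$. The last assertion follows from Proposition \ref{ring}(1).
\end{proof}

\section{Excluding polarized decompositions}

Apply Lemma \ref{rep} to $A=B$. We obtain $\rho':\Gamma\to\GL_n(B')$ and $f:R\to B'$. Let $\bb K=\operatorname{Frac}B$ and $V=\rho'\otimes\ol{\bb K}$. We prove that $V$ can be neither reducible nor irreducible.

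\subsection{The reducible case}

We first show that automorphy extends over the whole component of $\operatorname{Spec}\bb T$ defined by $\theta$. Let $\mf P\subset P$ be the kernel of $P\to\bb T\to B$.

\begin{lemma}\label{closed}
Let $\varphi:P/\mf P\to\mc O$ be an $\mc O$-algebra homomorphism which kills $\mf a$. Then $M(\mc O)$ contains a non-zero vector on which $\mathbf T$ acts through $\varphi$.
\end{lemma}

\begin{proof}
We have $\dim\widehat{\bb T}\le s=\dim B$. So $\mf P$ is minimal over $\mf J$, and has height $g$.

Let $x_i$ denote the action of $X_i$ through the Hecke algebras $\bb T_N$, and keep the notation $X_i$ for its action on coefficients. Let $\bb M$ be the Koszul complex of the operators $X_i-x_i$ on $M(P)$. It is a complex of flat $P$-modules in homological degrees $0,\dots,g$.

For $f_N\in P$ we have $f_N(X)-f_N(x)\in\sum_i(X_i-x_i)\bb T_N[[X]]$. Pass to the limit. If $t\in\mathbf T$ and $h\in P$ have the same image in $\bb T$, we find that
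\begin{equation}\label{koszul}
t-h=\textstyle\sum_i(X_i-x_i)h_i\quad\text{on }M(P),
\end{equation}
for operators $h_i$ commuting with $P$ and $\mathbf T$. In particular $\mf J$ kills the homology of $\bb M$.

The projectors $e_j$ give a non-zero $P$-linear map $H_0(\bb M)\to\mc H_0\cong B$. Hence $H_0(\bb M)_{\mf P}\ne0$. Let $r$ be the largest degree with $H_r(\bb M)_{\mf P}\neq0$. This module is killed by a power of $\mf P$, and $P_{\mf P}$ is regular of dimension $g$. Therefore
\[
H_{r+g}(\bb M\otimes_Pk(\mf P))=\operatorname{Tor}_g(H_r(\bb M)_{\mf P},k(\mf P))\cong H_r(\bb M)_{\mf P}[\mf P]\ne0 .
\]
It follows that $r=0$, and that there is a non-zero $m\in M(P/\mf P)$ with $x_im=X_im$ for all $i$.

Regard $m$ as a function, and let $\mf c\subset P/\mf P$ be the ideal generated by its values. As $\mf c$ is a non-zero ideal in a Noetherian domain, there is a non-zero $\varphi$-linear map $\mf c\to\mc O$. The image of $m\in M(\mf c)$ in $M(\mc O)$ is non-zero and is killed by the $X_i-x_i$. By \eqref{koszul} it is the required vector.
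\end{proof}

\begin{proposition}\label{irr}
The representation $V$ is irreducible.
\end{proposition}

\begin{proof}
Suppose not. The algebra spanned by $\rho'(\Gamma)$ contains the diagonal matrices and is stable under transposition. So $\rho'=\rho_I'\oplus\rho_{II}'$ for a partition of the basis. This lifts a decomposition $\rho=\rho_I\oplus\rho_{II}$.

Let $\kappa$ be as in Lemma \ref{kappa}, and put $\Psi=(1+z)^\kappa:\Gamma\to\mc O[[z]]^\times$. This character is anticyclotomic and unramified at $p$. So $(\rho'_I\otimes\Psi)\oplus\rho'_{II}$ defines a homomorphism $\widetilde f:R\to B'[[z]]$, which specializes to $f$ at $z=0$.

By Proposition \ref{ring}(1), $\ker f$ is a minimal prime. Hence $\ker\widetilde f=\ker f$. By \eqref{gen} we have $B\subset f(R)$. Reducing $\widetilde f$ modulo the maximal ideal of $B'$, we obtain a local homomorphism $B\to E[[z]]$ with
\[
\theta(T(\gamma))\longmapsto\Psi(\gamma)\tr\rho_I(\gamma)+\tr\rho_{II}(\gamma).
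\]
By \eqref{lgc} it sends $1+y_{v,i}$ to $1$ or to $\Psi(t_v)$. So it maps a set of topological generators of $P/\mf P$, and hence all of $P/\mf P$, into $\mc O[[z]]$.

Now put $z=\zeta_p-1$. Then $\Psi$ becomes a character $\psi$ of order $p$ which kills every $t_v$, and so is a character of $G_{F,S}$. We get $\varphi:P/\mf P\to\mc O$, killing $\mf a$, whose Galois representation is $(\rho_I\otimes\psi)\oplus\rho_{II}$.

Take the eigenvector given by Lemma \ref{closed}. No ratio of eigenvalues of $\rho(\sigma_v)$ is a root of unity, so by \eqref{lgc} the operator $\delta$ acts on it by a non-zero scalar. By \eqref{old}, its eigensystem occurs at level $U'$. Thus $(\rho_I\otimes\psi)\oplus\rho_{II}\cong r_\Pi$ for an isobaric representation $\Pi$.

The isobaric sums of the $\Pi\otimes\psi^j$ and of the $\pi\otimes\psi^j$, over $j\in\bb Z/p$, have the same Satake parameters almost everywhere. They therefore have the same cuspidal summands \cite{JS81}. Since $\pi$ is cuspidal, $\pi\cong\Pi\otimes\psi^j$ for some $j$. Then $\rho_I\otimes\psi^{j+1}\cong\rho_I$ and $\rho_{II}\otimes\psi^j\cong\rho_{II}$. This forces $\psi^{j+1}=\psi^j=1$, a contradiction.
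\end{proof}

\subsection{The irreducible case}

\begin{lemma}\label{levi}
Let $\mf p'\subset B'$ be a prime of height at most one. The Zariski closure of the image of $\rho'\bmod\mf p'$ is a Levi subgroup of $\GL_n$ which contains the diagonal torus. For $\mf p'=0$ it is $\GL_n$.
\end{lemma}

\begin{proof}
Call this group $H$. The algebra it spans contains the diagonal matrices and is stable under transposition. It is therefore a product of full matrix blocks, and $H$ is reductive.

Since $\#Q\ge2$, for some $v$ the eigenvalues $1+y_{v,i}$ of $t_v$ stay multiplicatively independent modulo $\mf p'$. So $H^\circ$ has rank $n$, and is a Levi subgroup. It remains to show that $H$ and $H^\circ$ have the same commutant.

Let $\Gamma'\subset\Gamma$ be the preimage of $H^\circ$. As $\rho(\Gamma')$ spans $\mf d$, some $x\in E[\Gamma']$ has $n$ distinct eigenvalues in $E$ on $\rho$. Every idempotent commuting with $H^\circ$ is a sum of eigenprojectors of $x$. These idempotents thus have entries in $B'/\mf p'$, and have distinct reductions, which are central in $\mf d$. The group $\Gamma$ permutes the idempotents and fixes their reductions. So it fixes them.

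The last statement follows from Proposition \ref{irr}.
\end{proof}

\begin{lemma}\label{wedge}
As representations of $\mc G$, we have $\mc H_1\otimes\ol{\bb K}\cong(\wedge^2V)(1)$.
\end{lemma}

\begin{proof}
Choose $\gamma_1,\dots,\gamma_{n^2}\in\mc G$ whose images span $\mathrm{End}(V)$. By Chebotarev's theorem there is $D\in\mathbf T$ which acts at each level by $\det(\tr r_\Pi(\gamma_a\gamma_b))_{a,b}$ on every eigenspace, for both $Y_0$ and $Y_1$. Then $\theta(D)\ne0$, while $D$ kills the eigenspaces with $\Pi$ not cuspidal. By Theorem \ref{unitary}(2) and \eqref{trace},
\[
\tr(Dt\mid\mc H_1)=\tbinom n2\,\theta(Dt)\qquad(t\in\mathbf T).
\]
By linear independence of characters, $\theta$ occurs in $\mc H_1\otimes\ol{\bb K}$ with multiplicity $\binom n2$. So it is the only eigencharacter.

For $\gamma\in\mc G$, choose in the same way a polynomial $P_\gamma\in\mathbf T[X]$ which interpolates the characteristic polynomials of $\epsilon(\gamma)\wedge^2r_\Pi(\gamma)$. By Theorem \ref{unitary}(3) and \eqref{trace}, all positive powers of $P_\gamma(\gamma)$ have trace zero on $\mc H_1$. So every eigenvalue of $\gamma$ on $\mc H_1$ is an eigenvalue on $(\wedge^2V)(1)$.

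This property extends to the Zariski closure of $\mc G$ acting on $V\oplus\epsilon\oplus(\mc H_1\otimes\ol{\bb K})^{\mathrm{ss}}$. That closure is reductive. The kernel of its map to $\GL(V)\times\bb G_m$ is unipotent, and so trivial. The map is onto by Lemma \ref{levi}, because $\epsilon(t_v)=1$.

Thus $(\mc H_1\otimes\ol{\bb K})^{\mathrm{ss}}$ is a representation of $\GL(V)\times\bb G_m$ whose weights occur in $(\wedge^2V)(1)$. These weights form one Weyl orbit, and the dimensions agree. The lemma follows.
\end{proof}

\begin{proposition}\label{descent}
After enlarging $E$, the representation $\rho'$ has entries in $B$.
\end{proposition}

\begin{proof}
The ring $B$ is factorial, and its units become squares after a finite extension of $E$. By \eqref{square}, it suffices to show that each $T(\varepsilon_ax\varepsilon_bx^*)$ is a square in the strict henselization $A$ of $B$ at each prime $\mf p$ of height one.

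The space $V_{\bb K}=\mc A\varepsilon_1\otimes\bb K$ is a $\bb K$-form of $V$. It carries the symmetric form $\langle x,y\rangle=T(x^*y)$. By Lemma \ref{wedge}, $\mc H_1\otimes\bb K\cong(\wedge^2V_{\bb K})(1)$. By Schur's lemma, the pairing of Lemma \ref{pairing} is $\eta\cdot\wedge^2\langle\,,\rangle$ for some $\eta\in\bb K^\times$.

By Lemma \ref{levi}, there is $\gamma\in\mc G$ such that $\wedge^2(\rho'(\gamma)\,{}^t\rho'(\gamma))$ has distinct eigenvalues modulo a prime above $\mf p$. Put $h=\gamma(c\gamma c)^{-1}$. It is self-adjoint on $V$ and on $\mc H_1$. On each of them its eigenvalues lie in $A$ and are residually distinct.

Let $w_1,\dots,w_n$ be an orthogonal eigenbasis of $h$ over $\operatorname{Frac}A$. The unimodular lattice $\mc H_1\otimes A$ is the orthogonal sum of its intersections with the lines spanned by the $w_a\wedge w_b$. So $\eta\langle w_a,w_a\rangle\langle w_b,w_b\rangle$ has even valuation whenever $a\ne b$. Since $n\ge3$, the valuations of the $\langle w_a,w_a\rangle$ all have the same parity. After scaling the form and the vectors, we may assume that the $w_a$ are orthonormal.

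The eigenprojectors of $h$ lie in $\mc A\otimes A$. As in \eqref{square}, the matrix entries of $\mc A$ in the basis $(w_a)$ have squares in $A$, and so lie in $A$. Thus $\bigoplus Aw_a$ is a unimodular $\mc A$-stable lattice. The idempotents $\varepsilon_a$ split it orthogonally, so it has an orthonormal basis adapted to them. In that basis $T(\varepsilon_ax\varepsilon_bx^*)$ is the square of a matrix entry of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
By Proposition \ref{descent}, $f$ is a homomorphism $R\to B$. The trace of a first-order deformation depends only on its component in $Z$. So by \eqref{gen}, the tangent space of $B$ injects into $Z$. Both have dimension $s$. By Proposition \ref{ring}(2), $V$ is reducible. This contradicts Proposition \ref{irr}, and hence $k=1$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{An example that the method leaves open}

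\begin{example}\label{ex}
Let $n=7$ and $G^{\mathrm{der}}=G_2$. By Theorem \ref{main}, the derived group of $H_\lambda$ is $G_2$, $\mathrm{SO}_4$ or $\mathrm{SL}_3$, and by \cite{Dai26} it is $G_2$ for a set of primes of density one. In the case of $\mathrm{SL}_3$, the polarization can exchange the two three-dimensional summands, as observed in \cite{FW25}. The Euler characteristic $\chi(\mf d)$ is then negative, and the dimension counts of Section \ref{sec:def} fail. We cannot exclude this case at an individual prime.
\end{example}

\end{document}
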